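\documentclass{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{hardagain}{Theorem \ref{thm:hard}}
\newtheorem*{algagain}{Theorem \ref{thm:alg}}
\newcommand{\vo}{\mathbf{1}}
\newcommand{\vz}{\mathbf{0}}
\newcommand{\eps}{\epsilon}

\title{The Approximation Threshold of\\ Column-Sparse Packing Integer Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give asymptotically matching bounds on the polynomial-time approximability of packing integer programs $\{\max cx : Ax\le b,\ \vz\le x\le d\}$ in which each column of $A$ has at most $k$ nonzeroes, with $k$ part of the input. The best ratio was known to lie between $k/4$ and $2k$, up to lower-order terms. Our main result is that no polynomial-time algorithm has ratio $(1-\eps)k$, for any fixed $\eps>0$, unless 3SAT on $N$ clauses has a randomized algorithm running in time $2^{\sqrt N(\log N)^{O(1)}}$. The reduction nests many copies of a tiling gadget so that all levels share the same knapsack constraints. We match it with a deterministic algorithm of ratio $(1+\eps)k+O_\eps(1)$. Under the same assumption, it follows that the threshold for general sparse packing is four times the threshold for its 0-1 case, $k$-set packing.
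\end{abstract}

\section{Introduction}
How well can a packing problem be approximated if all we know is that each variable occurs in few constraints? Pritchard and Chakrabarty~\cite{PC11} asked for the best approximation ratios of sparse integer programs. For row-sparse and column-sparse covering, the leading term of the answer is known. In this paper we determine it for column-sparse packing.

A \emph{packing integer program} (PIP) has the form $\{\max c\cdot x: Ax\le b,\ \vz\le x\le d,\ x \text{ integral}\}$, where all data are nonnegative and rational. It is \emph{$k$-column-sparse} ($k$-CS) if no column of $A$ has more than $k$ nonzeroes. An \emph{$\alpha$-approximation algorithm} finds a feasible solution worth at least $1/\alpha$ of the optimum; a randomized one must do so with probability at least $2/3$. Throughout, \emph{$k$ is part of the input}, so a polynomial running time is bounded by one polynomial for all $k$. We write $n$ for the number of variables, $\vo$ for the all-ones vector, $\vo_X$ for the indicator vector of a set $X$, $x(X)$ for $\sum_{j\in X}x_j$, and $[a]$ for $\{1,\dots,a\}$.

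\subsection{Lower Bounds for $k$-Column-Sparse Packing}
Previous lower bounds for large $k$ come from $k$-set packing, the case in which $A$ is 0-1 and $b=\vo$. Hazan et al.~\cite{HSS06} proved $\Omega(k/\log k)$-hardness. Assuming $\mathsf{NP}\not\subseteq\mathsf{BPP}$, Lee et al.~\cite{LST25} raised this to about $k/12$, and Minzer and Zheng~\cite{MZ26} to about $k/8$. Very recently, Hajiaghayi and Mittal~\cite{HM26} and Hu et al.~\cite{Hu26} showed that $k/4$ is asymptotically the right answer for set packing. The algorithm of~\cite{Hu26} allows weights and takes $k$ as part of the input. Any stronger lower bound must therefore go beyond set packing. Our main result, proved in Section~\ref{sec:hard}, does so.

\begin{theorem}\label{thm:hard}
Fix $\eps>0$. Suppose that a randomized polynomial-time algorithm approximates $k$-CS PIPs within $(1-\eps)k$ for all sufficiently large $k$. Then 3SAT on $N$ clauses has a bounded-error randomized algorithm with running time $2^{\sqrt N(\log N)^{O(1)}}$. This holds even for programs with $b=\vo$ and $d=\vo$.
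\end{theorem}

The assumption that 3SAT has no such algorithm is stronger than $\mathsf{NP}\not\subseteq\mathsf{BPP}$. It asks for much less than the randomized exponential time hypothesis~\cite{IPZ01}; for example, it would survive an algorithm with running time $2^{N^{0.51}}$. In the hard instances $k$ grows with $n$, so the theorem does not apply to algorithms that take time $n^{f(k)}$.

\subsection{Algorithms for $k$-Column-Sparse Packing}
The first ratio depending on $k$ alone appeared in the conference version of~\cite{PC11}, and the journal version obtains $2k^2+2$. Bansal et al.~\cite{BKNS12} achieved $\mathrm ek+o(k)$ by rounding a strengthened linear program (LP), and showed that its integrality gap is at least $2k-1$. Brubach et al.~\cite{BSSX20} nearly met this gap with ratio $2k+o(k)$. In Section~\ref{sec:alg} we show that Theorem~\ref{thm:hard} is tight, by adding cutting planes to that LP.

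\begin{theorem}\label{thm:alg}
For every fixed $\eps>0$ there is a deterministic polynomial-time $\bigl((1+\eps)k+O_\eps(1)\bigr)$-approximation algorithm for $k$-CS PIPs.
\end{theorem}

\subsection{Other Work}
In demand matching, the nonzeroes within each column are equal. Parekh~\cite{Pa11} gave ratio $2k$ for this case and ratio $3$ when $k=2$. Goemans and Pan~\cite{GP26} recently improved the latter to about $2.914$.

Several of our ingredients are known. Lemma~\ref{lem:token} is a randomized clique reduction in the style of~\cite{BS92,FGLSS96,CCK17}, written with knapsack constraints. Our tiles are modelled on Feige's use of many provers for set cover~\cite{Fe98}. The main new step is the nesting in Section~\ref{sec:nest}. The algorithm uses a conflict digraph as in~\cite{PC11,BSSX20}, prices in the manner of fractional local ratio~\cite{BHNSS06}, alteration as in~\cite{BKNS12}, and the round-or-cut method~\cite{CFLP00}. The idea that local search forces most items to be blocked twice goes back to Hurkens and Schrijver~\cite{HS89}. Well-separated weight classes and local solutions of bounded size also appear in~\cite{HM26,Hu26}.

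\subsection{Summary}
Table~\ref{tab} compares the bounds. It was observed in~\cite{PC11} that the best lower bounds known for sparse programs all held for 0-1 data. For column-sparse packing, Theorem~\ref{thm:hard} and~\cite{Hu26} show that such instances are not the hardest.

\begin{table}[ht]
\centering
\begin{tabular}{|l|cc|}
\hline
 & lower bound & upper bound\\
\hline
weighted $k$-set packing & $k/4$ & $k/4$\\
$k$-CS PIP, previously & $k/4$ & $2k$\\
$k$-CS PIP, this paper & $\mathbf{k}$ & $\mathbf{k}$\\
\hline
\end{tabular}
\caption{Polynomial-time approximability for large $k$, up to factors $1\pm\eps$. The lower bounds $k/4$ assume $\mathsf{NP}\not\subseteq\mathsf{BPP}$; ours uses the assumption discussed after Theorem~\ref{thm:hard}.}\label{tab}
\end{table}

\section{Hardness of $k$-Column-Sparse PIPs}\label{sec:hard}
We begin with a sketch. The gadget has a ground set $U$ and $t\approx k$ \emph{tracks}. Each track offers subsets of $U$ called \emph{tiles}, and a chosen tile earns its measure. Below every point of $U$ hangs a scaled copy of the construction, which is lost as soon as the point is covered in any track. If a given formula is satisfiable, tiles from all $t$ tracks can be stacked on the same small part of $U$, so each lost point pays $t$ times. Otherwise the chosen tiles are almost disjoint, and each lost point pays about once. After enough levels the gap is nearly $t$.

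The difficulty is to keep the columns sparse. A variable can afford only one constraint per track to express its conflicts with all the levels above it. In exchange, a tile must appear in a separate constraint for every copy below it. We therefore need the whole tree of copies to have far fewer than $t$ nodes. This is possible because $|U|$ will depend only logarithmically on $t$.

\subsection{Preliminaries}
We use two forms of the PCP theorem.

\begin{fact}[Dinur~\cite{Di07}]\label{fact:pcp}
There are a constant $\gamma>0$ and a polynomial-time map from 3CNF formulas with $N_0$ clauses to 3CNF formulas with $N_0(\log N_0)^{O(1)}$ clauses, such that satisfiable formulas stay satisfiable, and unsatisfiable ones become formulas in which every assignment falsifies at least a $\gamma$ fraction of the clauses.
\end{fact}

A \emph{label cover instance} is a biregular bipartite graph $(V,Y,E)$ with alphabets $\Sigma_V,\Sigma_Y$ and a map $\pi_e:\Sigma_V\to\Sigma_Y$ for each edge. A labelling $\psi$ satisfies $e=vy$ if $\pi_e(\psi(v))=\psi(y)$.

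\begin{fact}[\cite{ALMSS98,Raz98}; see \cite{Fe98} for regularity]\label{fact:lc}
Given a 3CNF formula with $N$ clauses and $0<s\le 1/2$, one can construct a label cover instance in time $N^{O(\log(1/s))}$ such that some labelling satisfies all edges if the formula is satisfiable, and no labelling satisfies more than an $s$ fraction otherwise.
\end{fact}

From now on $\varphi$ is a formula produced by Fact~\ref{fact:pcp}, and $N$ is its number of clauses, which we may assume is large.

Call a family of maps $h_1,\dots,h_a:Z\to[Q]$ \emph{spread} if, for uniformly random $z\in Z$, each $h_i(z)$ is uniform and
\[\Pr[h_i(z)=q,\ h_{i'}(z)=q']\le 2/Q^2\qquad\text{for all } i\ne i' \text{ and all } q,q'.\]

\begin{lem}\label{lem:hash}
A spread family with $|Z|=O(Q^2\log(2aQ))$ can be constructed in expected time polynomial in $a$ and $Q$.
\end{lem}
\begin{proof}
Identify $[Q]$ with $\mathbb Z_Q$. Take a set $Z_0$ of size $\lceil 9Q\ln(2aQ)\rceil$ and independent random maps $h_i^0:Z_0\to\mathbb Z_Q$. Put $Z=Z_0\times\mathbb Z_Q$ and $h_i(z,w)=h_i^0(z)+w$. Each $h_i$ is uniform. The second condition says that $h_i^0-h_{i'}^0$ takes each value on at most $2|Z_0|/Q$ points. By the Chernoff and union bounds, it fails with probability at most $a^2Q\,\mathrm e^{-|Z_0|/(3Q)}\le 1/8$. We check the condition and repeat if necessary.
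\end{proof}

The next lemma will limit the number of tiles that can be chosen when $\varphi$ is unsatisfiable.

\begin{lem}\label{lem:token}
For positive integers $C$ and $D$, in randomized time $2^{O(N/C)}(ND)^{O(1)}$ we can construct a $2D$-CS system of packing constraints with right-hand side $\vo$, whose 0-1 variables (called \emph{tokens}) are partitioned into sets $\Lambda_1,\dots,\Lambda_D$, such that:
\begin{enumerate}
\item[(a)] the system includes the constraints $x(\Lambda_j)\le1$;
\item[(b)] if $\varphi$ is satisfiable, some feasible solution has a token from every $\Lambda_j$;
\item[(c)] otherwise, with probability at least $1-(2/\mathrm e)^{3N}$, every feasible solution has fewer than $C$ tokens.
\end{enumerate}
\end{lem}
\begin{proof}
For each $j\in[D]$ draw a list of $\ell=\lceil(3N/C+\ln D)/\gamma\rceil$ independent random clauses. Let $\Lambda_j$ have one token for each assignment to the variables of this list that satisfies the list. Thus $|\Lambda_j|\le 8^\ell$.

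For $j\ne j'$ and $\lambda\in\Lambda_j\cup\Lambda_{j'}$, read the values that $\lambda$ gives to the variables common to lists $j$ and $j'$, in order of index, as the binary digits of a number $\langle\lambda\rangle_{jj'}\in[0,1)$. In addition to the constraints in (a), impose for each ordered pair $j\neq j'$
\[\sum_{\lambda\in\Lambda_j}\langle\lambda\rangle_{jj'}\,x_\lambda+\sum_{\lambda\in\Lambda_{j'}}\bigl(1-\langle\lambda\rangle_{jj'}\bigr)x_\lambda\le1 .\]
A token occurs in at most $2D-1$ constraints. Tokens from $\Lambda_j$ and $\Lambda_{j'}$ satisfy the constraints for both $(j,j')$ and $(j',j)$ exactly when they agree on the common variables. Hence a set with at most one token from each $\Lambda_j$ is feasible if and only if its tokens are restrictions of one assignment. This gives (b). If $\varphi$ is unsatisfiable, the probability that some assignment satisfies some $C$ of the lists is at most $2^{3N}D^C\mathrm e^{-\gamma\ell C}\le(2/\mathrm e)^{3N}$, which gives (c).
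\end{proof}

\subsection{The Tiling Gadget}
Fix $\delta\le\min\{\eps/8,1/10\}$ with $1/\delta$ an integer; hidden constants may depend on $\delta$. Set
\[C=\lceil\sqrt N\rceil,\qquad B=\frac{2C}{\delta},\qquad P=\frac B\delta,\qquad R=\frac{4C}{\delta^2},\qquad m=\frac R\delta,\qquad s=\frac{\delta^4}{2C^2},\qquad t=P\cdot2^{\lceil C\log^3N\rceil}.\]
Apply Fact~\ref{fact:lc} to $\varphi$ and $s$. The resulting instance has size $2^{O(\log^2N)}$. Let $Q$ be the degree of the vertices in $Y$, and number the edges at each such vertex by $[Q]$. Using Lemma~\ref{lem:hash}, take three spread families
\[f_p:Z_1\to[Q]\quad(p\in[P]),\qquad g_\beta:Z_2\to[R]\quad(\beta\in\Sigma_Y),\qquad h_i:Z_3\to[B]\quad(i\in[t]).\]
The ground set is $U=Y\times Z_1\times Z_2\times Z_3\times[R]$, with uniform probability measure $\mu$. We have $\log|U|=O(\log^2N+\log\log t)=O(\log^2N)$ and $m=O(C)$. So for large $N$,
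\begin{equation}\label{eq:small}
2|U|^m\le\delta t .
\end{equation}

Split the set $[t]$ of tracks into $P$ equal \emph{classes}. For a point $u=(y,z_1,z_2,z_3,r)$ and a class $p$, let $e_p$ be edge number $f_p(z_1)$ at $y$, and let $v_p$ be its end in $V$. For a track $i$ of class $p$, and for $q\in[B]$, $v\in V$, $\alpha\in\Sigma_V$, define the tile
\[T(i,q,v,\alpha)=\bigl\{u\in U:\ v_p=v,\ \ h_i(z_3)=q,\ \ r=g_{\pi_{e_p}(\alpha)}(z_2)\bigr\}.\]
Tiles with different parameters count as different tiles. By biregularity $v_p$ is uniform on $V$, so every tile has measure $1/(|V|BR)$. We say that the tile above has \emph{label} $\alpha$ and occupies \emph{slot} $(i,q)$ of \emph{team} $(p,v)$. Each team has $D:=Bt/P=\delta t$ slots.

\begin{lem}\label{lem:tiles}
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, there are a set $U^*\subseteq U$ of measure $1/R$ and a family $\mathcal F^*$ with one tile in each slot of each team, such that for every track, the tiles of $\mathcal F^*$ in that track partition $U^*$.
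\item[(b)] If $\varphi$ is unsatisfiable, and a family $\mathcal F$ has at most $C$ tiles from each team, in distinct slots, then
\[(1-2\delta)\sum_{T\in\mathcal F}\mu(T)\le\mu\Bigl(\bigcup\mathcal F\Bigr)+\frac\delta m .\]
\end{enumerate}
\end{lem}
\begin{proof}
For (a), let $\psi$ satisfy all edges. Take $U^*=\{u: r=g_{\psi(y)}(z_2)\}$ and all tiles $T(i,q,v,\psi(v))$. Within a track $i$ of class $p$, these tiles partition $U^*$ according to the values of $v_p$ and $h_i(z_3)$.

For (b), put $w=\sum_{T\in\mathcal F}\mu(T)$. The difference $w-\mu(\bigcup\mathcal F)$ is at most the sum of $\mu(T\cap T')$ over unordered pairs of tiles in $\mathcal F$. We show that this sum is at most $2\delta w+\delta/m$.

Two tiles of $\mathcal F$ in the same class can meet only if they are in the same team and in different tracks. In that case $\mu(T\cap T')\le(2/B)\mu(T)$, since the $h_i$ are spread. So pairs in the same class contribute at most $(2C/B)w=\delta w$.

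For pairs in different classes, condition on $(y,z_1)$, which fixes all $e_p$ and $v_p$. Call the tiles of $\mathcal F$ in the teams $(p,v_p)$ \emph{present}. There are at most $PC$ of them, each has conditional measure $1/(BR)$, and all other tiles have conditional measure zero. The \emph{projection} of a present tile with class $p$ and label $\alpha$ is $\pi_{e_p}(\alpha)$.

Two present tiles with different classes and different projections meet in conditional measure at most $(2/B^2)(2/R^2)$. This is a $4/(BR)$ fraction of either tile. After averaging over $(y,z_1)$, such pairs contribute at most $\frac{4PC}{BR}w=\delta w$.

Two present tiles with different classes and equal projections meet in conditional measure at most $2/(B^2R)$. It remains to count these pairs. Number the tiles of $\mathcal F$ within each team. For $p\in[P]$ and $a\in[C]$, let $\psi_{p,a}(v)$ be the label of tile number $a$ of team $(p,v)$, or any label if there is no such tile. If $e=vy$ and $e'=v'y$ are independent random edges at a random $y$, then
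\[\Pr\bigl[\pi_e(\psi_{p,a}(v))=\pi_{e'}(\psi_{p',a'}(v'))\bigr]\le s,\]
because fixing $e'$ for every $y$ turns the right-hand side of the equality into a labelling of $Y$. For $p\ne p'$, the pair $(e_p,e_{p'})$ takes each value with at most twice the probability that $(e,e')$ does. So the expected number of the pairs in question is at most $\frac12(PC)^2\cdot2s$, and they contribute at most
\[\frac{2(PC)^2s}{B^2R}=\frac{\delta^2}R=\frac\delta m.\qedhere\]
\end{proof}

\subsection{Nesting the Gadget}\label{sec:nest}
A \emph{node} is a string over the alphabet $U$ of length at most $m$. By \eqref{eq:small} there are at most $\delta t$ nodes. Apply Lemma~\ref{lem:token} once, with the above $C$ and $D$, and number the slots of every team by $[D]$.

Our program has a 0-1 variable $(\sigma,T,\lambda)$ for each node $\sigma$ of length less than $m$, each tile $T$, and each token $\lambda\in\Lambda_j$, where $j$ is the slot of $T$. Its profit is $|U|^{-|\sigma|}\mu(T)$. We say that this variable \emph{lives at} $\sigma$, and that it \emph{covers} every node having a prefix $\sigma u$ with $u\in T$. Its track and team are those of $T$. There are two kinds of constraints.

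\begin{itemize}
\item \emph{Team constraints.} For each node and each team, impose the system of Lemma~\ref{lem:token} on the variables of that team living at that node. Here $(\sigma,T,\lambda)$ receives the coefficients of $\lambda$.
\item \emph{Track constraints.} For each node $\rho$ and each track $i$, impose
\begin{equation}\label{eq:track}
x(\text{variables of track $i$ that cover }\rho)+\frac1n\,x(\text{variables living at }\rho)\le1,
\end{equation}
where $n$ is the total number of variables.
\end{itemize}

A variable occurs in at most $2D=2\delta t$ team constraints, in $t$ track constraints for the node where it lives, and in one track constraint for each node that it covers. So the program is $k$-CS for $k=(1+3\delta)t$. It can be written down in time $2^{O(\sqrt N\log^3N)}$.

\begin{prop}\label{prop:gap}
If $\varphi$ is satisfiable, the optimum is at least $(1-\delta)t$. If $\varphi$ is unsatisfiable and the event in Lemma~\ref{lem:token}(c) holds, the optimum is at most $(1+\delta)/(1-2\delta)$.
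\end{prop}
\begin{proof}
Suppose that $\varphi$ is satisfiable. Call a node \emph{open} if none of its letters lies in $U^*$. At every open node of length less than $m$, choose the tiles of $\mathcal F^*$, with the tokens from Lemma~\ref{lem:token}(b). The team constraints hold.

Consider \eqref{eq:track}. If $\rho$ is open, no chosen variable covers it, and the second term is at most 1. If $\rho$ is not open, the second term is zero. Let $\sigma u$ be the shortest prefix of $\rho$ with $u\in U^*$. A chosen variable that covers $\rho$ must live at $\sigma$ and have $u$ in its tile, and track $i$ has exactly one such variable. So the solution is feasible. A fraction $(1-1/R)^j$ of the nodes of length $j$ are open, and hence the profit is
\[\sum_{j=0}^{m-1}\Bigl(1-\frac1R\Bigr)^j\frac tR\ \ge\ (1-\mathrm e^{-1/\delta})\,t\ \ge\ (1-\delta)t.\]

Now suppose that $\varphi$ is unsatisfiable, and take any feasible solution. Let $\mathcal F_\sigma$ be the family of tiles chosen at $\sigma$. By the team constraints, Lemma~\ref{lem:tiles}(b) applies to it. Let $L_\sigma\subseteq U^m$ be the set of nodes of length $m$ covered by the chosen variables living at $\sigma$. Its density in $U^m$ is $|U|^{-|\sigma|}\mu(\bigcup\mathcal F_\sigma)$.

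We claim that the sets $L_\sigma$ are disjoint. If $L_\sigma$ and $L_\rho$ meet and $\sigma\ne\rho$, then one of the two nodes, say $\sigma$, is a proper prefix of the other, and a chosen variable living at $\sigma$ covers $\rho$. Some chosen variable lives at $\rho$, so \eqref{eq:track} fails for the track of the covering variable. This proves the claim. Since $\sum_{|\sigma|<m}|U|^{-|\sigma|}=m$, we obtain
\[(1-2\delta)\sum_{|\sigma|<m}|U|^{-|\sigma|}\sum_{T\in\mathcal F_\sigma}\mu(T)\ \le\ \sum_{|\sigma|<m}|U|^{-|\sigma|}\Bigl(\mu\bigl(\textstyle\bigcup\mathcal F_\sigma\bigr)+\dfrac\delta m\Bigr)\ \le\ 1+\delta.\qedhere\]
\end{proof}

\begin{hardagain}
A randomized polynomial-time $(1-\eps)k$-approximation algorithm for $k$-CS PIPs with large $k$ yields a randomized algorithm for 3SAT on $N_0$ clauses with running time $2^{\sqrt{N_0}(\log N_0)^{O(1)}}$.
\end{hardagain}
\begin{proof}
Apply Fact~\ref{fact:pcp} and build the program above. The ratio of the two bounds in Proposition~\ref{prop:gap} is
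\[\frac{(1-\delta)(1-2\delta)}{(1+\delta)(1+3\delta)}\,k\ \ge\ (1-7\delta)k\ >\ (1-\eps)k.\]
Run the approximation algorithm, and accept if it finds a feasible solution with profit above $(1+\delta)/(1-2\delta)$. This decides satisfiability with bounded error in time $2^{O(\sqrt N\log^3N)}$, where $N=N_0(\log N_0)^{O(1)}$.
\end{proof}

\section{A Matching Algorithm for $k$-Column-Sparse PIPs}\label{sec:alg}
This section has its own notation. We first simplify the program. Variables with zero profit or a zero column are trivial. Every other variable has a largest feasible value $u$. Replace it by 0-1 variables representing bundles of $1,2,4,\dots$ copies and a remainder, with sizes summing to $u$. This preserves both the optimum and the column sparsity. After scaling, we may assume that $b=d=\vo$, that $A_{ij}\le1$, and that the profits are positive integers. We call the variables \emph{items}, and denote the set of items by $J$.

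Item $j$ is \emph{big} in row $i$ if $A_{ij}>1/2$. The relaxation of Bansal et al.~\cite{BKNS12} is
\[\mathcal L=\Bigl\{x\in[0,1]^J:\ Ax\le\vo,\ \ \sum_{j\text{ big in }i}x_j\le1\text{ for every row }i\Bigr\}.\]
Fix $\eps\le1/24$ with $1/\eps$ an integer; hidden constants may depend on $\eps$. By increasing $k$ to at most $(1+\eps)k+O(1)$, we may assume that $k=g^{10}$ for an integer $g$ that is large in terms of $\eps$. The heart of the algorithm is the following rounding statement.

\begin{prop}\label{prop:round}
Given $x\in\mathcal L$, in polynomial time we can find either a feasible set with profit at least $(1-12\eps)\,c\cdot x/k$, or an inequality that holds for all feasible 0-1 vectors and is violated by $x$.
\end{prop}

We first explain why this suffices.

\begin{algagain}
For every fixed $\eps>0$ there is a deterministic polynomial-time $\bigl((1+\eps)k+O_\eps(1)\bigr)$-approximation algorithm for $k$-CS PIPs.
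\end{algagain}
\begin{proof}
For an integer $\tau$, use the ellipsoid method~\cite{GLS88} to look for a point in the convex hull of the feasible 0-1 vectors with profit at least $\tau$. A query point outside $\mathcal L$, or with $c\cdot x<\tau$, is separated directly. Any other query point is passed to Proposition~\ref{prop:round}, and we stop if it returns a set. In polynomial time we either obtain profit at least $(1-12\eps)\tau/k$ or learn that the hull is empty. Binary search finds a $\tau$ with the first outcome such that $\tau+1$ has the second, so $\tau$ is at least the optimum. Rescaling $\eps$ finishes the proof.
\end{proof}

For the rest of the section fix $x\in\mathcal L$ and put $W=c\cdot x$. Draw an arc $j\to j'$ between distinct items if $j'$ is big in some row $i$ with $A_{ij}>0$. Two items are \emph{neighbours} if an arc joins them in either direction. We call $x(X)$ the \emph{mass} of $X$. The out-neighbours of any item have mass at most $k$.

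We will assign prices to the items, totalling about $W/(2k)$, so that the profit of an item can pay for certain of its neighbours. Local search then finds a set that pays for almost every item twice.

\subsection{Ranks and Prices}
Put $K=\eps^{-2/\eps}$ and $\eta=\eps^2/K$. Group the items by the integer $\lfloor\log_{1/\eps^2}c_j\rfloor$. For some residue modulo $1/\eps$, the groups with that residue contribute at most $\eps W$ to $c\cdot x$; discard them. Each run of groups between two consecutive discarded indices forms a \emph{window}. Profits differ by a factor of at most $K$ within a window, and by a factor of at least $\eps^{-2}$ between windows.

Let $k_1(j)$ be the mass of the out-neighbours of $j$ in heavier windows, and let $k_2(j)$ be the mass of those in its own window. Then $k_1(j)+k_2(j)\le k$.

\begin{lem}\label{lem:rank}
There is a constant $L=L(\eps)$ such that in polynomial time we can discard further items contributing at most $2\eps W$, and give each remaining item $j$ a \emph{rank} $r(j)\in[L]$, so that among the remaining neighbours of $j$ in its own window,
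\begin{enumerate}
\item[(a)] those of higher rank have mass at most $2k_2(j)+\eps k\le 3k$, and
\item[(b)] those of equal rank have mass at most $\eta k$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a window $V$, and write $\deg_U(j)$ for the mass of the neighbours of $j$ in $U$. Starting with $U=V$, repeatedly remove from $U$ the \emph{layer}
\[U'=\{j\in U:\deg_U(j)\le2k_2(j)+\eps k\}.\]
Counting each adjacent pair at the tail of one of its arcs gives $\sum_{j\in U}x_j(\deg_U(j)-2k_2(j))\le0$. Hence $\eps k\,x(U\setminus U')\le2k\,x(U')$, and each removal multiplies $x(U)$ by at most $2/(2+\eps)$. After a constant number of layers, at most $\eps x(V)/K$ mass is left, and we discard the items left.

Split each layer into $P=3K/(\eps\eta)$ parts, by placing its items one at a time in the part where their previously placed neighbours have the least mass. Then
\[\sum_jx_j\deg_{\mathrm{part}(j)}(j)\le\frac1P\sum_jx_j\deg_{\mathrm{layer}(j)}(j)\le\frac{3k\,x(V)}P .\]
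So the items with $\deg_{\mathrm{part}(j)}(j)>\eta k$ have mass at most $\eps x(V)/K$, and we discard them too. Give the parts distinct ranks, with earlier layers receiving lower ranks. Both (a) and (b) hold. The discarded mass is at most $2\eps x(V)/K$, so it carries at most a $2\eps$ fraction of the window's contribution to $c\cdot x$.
\end{proof}

Discarded items have price $y_j=0$ and play no further role. Go through the windows from lightest to heaviest, and through each window by increasing rank, setting
\begin{align*}
\ell_j&=y(\text{neighbours of $j$ of lower rank in its window})+2\,y(\text{neighbours of $j$ in lighter windows}),\\
y_j&=\frac{x_j\max\{c_j-\ell_j,\,0\}}{\eps k}.
\end{align*}
These numbers have polynomial bit length. Since $y_j\le c_jx_j/(\eps k)$, any set $X$ in the window of an item $s$ satisfies
\begin{equation}\label{eq:price}
y(X)\le\frac{Kc_s\,x(X)}{\eps k};\qquad\text{in particular, } y(X)\le\eps c_s\text{ if }x(X)\le\eta k .
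\end{equation}

\begin{lem}\label{lem:price}
We have $2y(J)\ge(1-6\eps)W/k$.
\end{lem}
\begin{proof}
Summing $c_jx_j\le\eps k\,y_j+x_j\ell_j$ over the remaining items gives
\[(1-3\eps)W\le\eps k\,y(J)+\sum_jx_j\ell_j .\]
Expand the last sum into terms $x_jy_{j'}$. The terms in which $j$ and $j'$ share a window, together with those in which $j$ is in a heavier window and $j'\to j$, total at most
\[\sum_{j'}y_{j'}\bigl(2k_2(j')+\eps k+2k_1(j')\bigr)\le(2+\eps)k\,y(J).\]
In every other term, $j\to j'$ and $c_{j'}\le\eps^2c_j$. These total at most $2\sum_jx_j\cdot k\cdot\eps^2c_j/(\eps k)\le2\eps W$. Thus $(1-5\eps)W\le2(1+\eps)k\,y(J)$, and the lemma follows.
\end{proof}

\subsection{Controlling Small Entries}
The arcs do not detect a row that is overloaded by items which are not big in it. We control such rows with a polynomial. Let $J_i=\{j:0<A_{ij}\le1/2\}$, and define
\[H_2(v)=\sum_i\sum_{j,p}c_jv_j\,A_{ip}v_p,\qquad H_3(v)=\sum_i\sum_{j,p,q}c_jv_j\,A_{ip}v_p\,A_{iq}v_q,\qquad H=H_3+g^{-5}H_2 .\]
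The inner sums run over ordered tuples of distinct elements of $J_i$. These polynomials are multilinear with nonnegative coefficients. By column sparsity,
\begin{equation}\label{eq:H}
H_2(v),\,H_3(v)\le k\,(c\cdot v)\qquad\text{whenever }v\ge\vz\text{ and }Av\le\vo .
\end{equation}

\begin{lem}\label{lem:alter}
From any set $S$ we can delete items of total profit at most $8H_3(\vo_S)$, so that in each row $i$ the remaining items of $J_i$ have total size at most 1.
\end{lem}
\begin{proof}
Delete $j\in S$ if, for some row $i$ with $j\in J_i$, the sum of $A_{ip}A_{iq}$ over ordered pairs of distinct $p,q\in(S\cap J_i)\setminus\{j\}$ is at least $1/8$. The deleted profit is at most $8H_3(\vo_S)$.

Suppose that the survivors in some $J_i$ have total size above 1. If one of them has size at most $1/4$, the others have total size $a>3/4$, and their pairs sum to at least $a^2-a/2>1/8$. Otherwise there are at least three survivors, all larger than $1/4$, and any two of them give a sum above $1/8$. In both cases a survivor should have been deleted.
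\end{proof}

The algorithm keeps a record $T$ of every item it has ever inserted, and we put
\[v=\vo_T+g^{-9}x .\]
An item $j$ is \emph{spoiled} if $\partial_jH(v)>c_j/g$. Since $T$ only grows, a spoiled item stays spoiled. A set $X$ disjoint from $T$ is \emph{cheap} if it is feasible and $H(v+\vo_X)-H(v)\le2c(X)/g$. By multilinearity, a single unspoiled item outside $T$ is cheap.

Define the constants $\Delta=3K/\eps^2$ and $M=(\Delta+1)^L+1$. As $g$ is large, $\eta k\ge M$.

\begin{lem}\label{lem:cheap}
Every feasible set $F$ of at least $\eta k$ unspoiled items outside $T$ has a cheap subset of size $M$.
\end{lem}
\begin{proof}
Let $X$ be a uniformly random $M$-subset of $F$, and put $\theta=M/|F|=O(g^{-10})$. Any $a$ given items of $F$ all lie in $X$ with probability at most $\theta^a$. Therefore $\mathrm E[H(v+\vo_X)]\le H(v+\theta\vo_F)$. We expand $H(v+\theta\vo_F)-H(v)$ in powers of $\theta$.

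The linear term is $\theta\sum_{j\in F}\partial_jH(v)\le\theta c(F)/g$. In a term of $H_3$ with two factors from $\theta\vo_F$ and one from $v$, at least one of the indices $p,q$ ranges over $F$. We sum out that index using $\sum_{p\in F}A_{ip}\le1$. This bounds all such terms together by
\[2\theta^2\sum_{j\in F}\partial_jH_2(v)\le2\theta^2g^5\sum_{j\in F}\partial_jH(v)\le2\theta^2g^4c(F).\]
The remaining terms are $\theta^2g^{-5}H_2(\vo_F)+\theta^3H_3(\vo_F)$, to which \eqref{eq:H} applies. Altogether, for large $g$,
\[\mathrm E[H(v+\vo_X)-H(v)]\le\theta c(F)\Bigl(\frac1g+2\theta g^4+\theta g^5+\theta^2g^{10}\Bigr)\le\frac{2\theta c(F)}g=\frac{2\,\mathrm E[c(X)]}g .\]
So some outcome $X$ is cheap.
\end{proof}

\subsection{Local Search}
The algorithm, shown in Figure~\ref{fig:alg}, maintains a set $S\subseteq T$ and treats the windows from heaviest to lightest. While window $V$ is being treated, an item $j\in V$ is \emph{available} if
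\begin{itemize}
\item $y_j>0$, $j\notin T$, and $j$ is not spoiled;
\item $j$ has no neighbour in $S$ from a heavier window; and
\item $j$ has at most $\Delta$ neighbours of lower rank in $S\cap V$.
\end{itemize}
The \emph{blockers} of $j$ are its neighbours in $S\cap V$ of rank at least $r(j)$. For $s\in S\cap V$, let $X_s$ be the set of available items whose only blocker is $s$.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.92\textwidth}
\textsc{RoundOrCut}$(x)$

Start with $S=T=\varnothing$. For each window $V$, from heaviest to lightest, repeat:
\begin{enumerate}
\item If an available item $j$ has no blocker, let $X=\{j\}$ and go to Step 4.
\item If $x(X_s)<\eta k$ for all $s\in S\cap V$, the window is finished.
\item Otherwise choose $s$ with $x(X_s)\ge\eta k$, and search exhaustively for a cheap $X\subseteq X_s$ of size $M$. If there is none, stop and return the inequality $z(X_s)\le\lceil\eta k\rceil-1$ in the variables $z$.
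\item Remove from $S$ all neighbours of items of $X$. Then add $X$ to both $S$ and $T$.
\end{enumerate}
After the last window, apply Lemma~\ref{lem:alter} to $S$ and return the result.
\end{minipage}}
\caption{The rounding algorithm.}\label{fig:alg}
\end{figure}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
No item is inserted twice and $M$ is a constant, so the running time is polynomial. An inequality returned in Step 3 is violated by $x$, and it is valid by Lemma~\ref{lem:cheap}. Suppose from now on that the algorithm finishes every window. Step 4 removes only items of the current window, so finished windows never change.

\emph{Feasibility.} Two neighbours can both belong to $S$ only if they were inserted together. So if an item of $S$ is big in row $i$, all items of $S$ that occur in row $i$ belong to a single feasible set $X$. Lemma~\ref{lem:alter} takes care of the other rows.

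\emph{The error terms.} While treating $V$, consider the potential $\sum_{s\in S\cap V}(\Delta+1)^{r(s)}$. An inserted item contributes at least 1 more than all of its lower-ranked neighbours in $S$ together. The common blocker in Step 3 contributes at most $M-1$. So every execution of Step 4 raises the potential by at least 1, and inserts at most $M$ items. The final potential is at most $M|S\cap V|$. Hence $|T\cap V|\le M^2|S\cap V|$, and at the end
\[c(T)\le KM^2c(S).\]
Write $\xi=(W/k+c(S))/g$. Every inserted set was cheap, so by \eqref{eq:H} the final vector $v$ satisfies
\[H(v)\le H(g^{-9}x)+\frac{2c(T)}g\le(g^{-27}+g^{-23})\,kW+\frac{2c(T)}g=O(\xi).\]
In particular, Lemma~\ref{lem:alter} deletes profit $O(\xi)$. A spoiled item has $c_jx_j\le g\,\partial_jH(v)\cdot g^9v_j=k\,v_j\,\partial_jH(v)$. Since $H$ has degree at most 3, the spoiled items have total price at most
\[\frac1\eps\sum_jv_j\,\partial_jH(v)\le\frac{3H(v)}\eps=O(\xi).\]
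Also $y(T)\le c(T)/(\eps k)=O(\xi)$.

\emph{The profit.} At the moment its window is finished, each item $j$ with $y_j>0$ falls under at least one of four cases.
\begin{enumerate}
\item[(i)] It is spoiled or lies in $T$. These items have total price $O(\xi)$.
\item[(ii)] It has more than $\Delta$ neighbours of lower rank in $S$ within its window. By Lemma~\ref{lem:rank}(a) and \eqref{eq:price}, the higher-ranked neighbours of any $s\in S$ in its window have price at most $3Kc_s/\eps$. So these items have total price at most $3Kc(S)/(\eps\Delta)=\eps c(S)$.
\item[(iii)] It lies in some $X_s$. By Step 2 and \eqref{eq:price}, these items have total price at most $\eps c(S)$.
\item[(iv)] It has a neighbour in $S$ from a heavier window, or it has at least two blockers. Charge $2y_j$ to that neighbour, or $y_j$ to each of two blockers. An item $s\in S$ is charged at most $\ell_s$ plus the price of the equal-ranked neighbours in its window. We have $\ell_s<c_s$ because $y_s>0$, and the second amount is at most $\eps c_s$ by Lemma~\ref{lem:rank}(b) and \eqref{eq:price}. So these items have total price at most $(1+\eps)c(S)/2$.
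\end{enumerate}
Adding the four bounds and using Lemma~\ref{lem:price}, we get
\[(1-6\eps)\frac Wk\ \le\ 2y(J)\ \le\ (1+5\eps)\,c(S)+O(\xi).\]
For large $g$, the returned set therefore has profit at least $c(S)-O(\xi)\ge(1-12\eps)W/k$.
\end{proof}

\section{Open Problems}
We do not know whether Theorem~\ref{thm:hard} holds under the assumption $\mathsf P\ne\mathsf{NP}$ alone. In our reduction the tokens take space $2^{\Theta(N/C)}$ or more, while the tree has depth proportional to $C$. Balancing the two produces the exponent $\sqrt N$, so a polynomial reduction seems to need a different idea.

It also remains to find the best ratio for fixed $k$, when time $n^{f(k)}$ is allowed. Its leading constant is at least $1/4$ by~\cite{HM26,Hu26} and at most 1 by Theorem~\ref{thm:alg}. Our gadget hides a subset of a ground set with fewer than $k$ points. Such an algorithm could try all subsets, so the answer for fixed $k$ may be below $k$.

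Finally, our hard instances have entries of very different sizes in the same column. It would be interesting to know whether demand matching in hypergraphs of rank $k$ is any harder than $k$-set packing.

\end{document}
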